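\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bp}{\mathbf{p}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}

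\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Large Galois orbits for just likely intersections]{Large Galois orbits for just likely intersections under degeneration of any toric rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a curve in $\Ag$ with a boundary point at which every isogeny factor of the generic fibre degenerates, for example any non-complete Hodge generic curve. We prove that each point at which the Mumford--Tate group drops has height bounded by a polynomial in its degree. This gives large Galois orbits for the intersections of the curve with special subvarieties of every type and codimension. It includes the just likely intersections with Humbert surfaces, which Daw and Orr left open. The proof applies Runge's method to torsion covers at many primes and constructs no period relations.
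\end{abstract}

\maketitle

\section{Introduction}

A point at which a family of abelian varieties acquires a complicated new endomorphism ought to have large degree. Daw and Orr formulate this as the PEL type large Galois orbits conjecture (LGO) \cite[Conj.~1.4]{DO}. They prove it for a curve $C\subset\Ag$ under three restrictions: $C$ is Hodge generic, the family degenerates to a torus at some boundary point, and the intersection is unlikely. The third restriction excludes the points at which a curve in $\mathcal{A}_2$ meets a Humbert surface, and they leave that case open \cite[Remarks~1.5 and~5.8]{DO}.

We remove the first and third restrictions, allow degenerations of any toric rank, and also treat special subvarieties which are not of PEL type.

Let $C\subset\Ag$ be a closed irreducible curve over $\Qbar$. Write $\langle Z\rangle$ for the smallest special subvariety containing $Z$. We call $s\in C$ \textbf{exceptional} if $\langle s\rangle\neq\langle C\rangle$. An exceptional point is \textbf{just likely} if $\langle s\rangle$ has codimension one in $\langle C\rangle$, and \textbf{unlikely} otherwise. Let $A_s$ be the abelian variety corresponding to $s$, and let $\fm_s$ be the Lie algebra of its Mumford--Tate group. We measure the complexity of $\langle s\rangle$ by
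\[
\Delta(s)=\bigl|\disc\bigl(\fm_s\cap\End H_1(A_s,\ZZ)\bigr)\bigr|,
\]
where the discriminant is taken for the trace form.

We say that $C$ \textbf{degenerates in every factor} if it has a branch at infinity along which no non-zero abelian subvariety of the geometric generic fibre has potentially good reduction. Multiplicative degeneration implies this condition. If the geometric generic fibre is simple, in particular if $C$ is Hodge generic, then the condition says only that $C$ is not complete.

\begin{theorem}\label{galois}
Let $C\subset\Ag$ be an irreducible curve over $\Qbar$ which degenerates in every factor. There are $c_1,c_2>0$ such that every $s\in C(\Qbar)$ satisfies
\[
[\QQ(s):\QQ]\geq c_1\max\bigl\{|\disc\End(A_s)|,\ \Delta(s)\bigr\}^{c_2}.
\]
\end{theorem}

Thus PEL type LGO holds for all non-complete Hodge generic curves, without any condition on codimension. For such a curve in $\mathcal{A}_2$, a point whose endomorphism ring is the quadratic order of discriminant $D>0$ has degree at least $c_1D^{c_2}$. We deduce Theorem~\ref{galois} from a height bound.

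\begin{theorem}\label{height}
Let $C$ be as in Theorem~\ref{galois} and let $h$ be a Weil height on $C$. There are $c_3,c_4>0$ such that every exceptional point $s\in C(\Qbar)$ satisfies
\[
h(s)\leq c_3[\QQ(s):\QQ]^{c_4}.
\]
\end{theorem}

The singular moduli in $\mathcal{A}_1$ show that the bound must depend on the degree. One input to the proof is very recent, namely the zero-free half-plane for Dedekind zeta functions (Theorem~\ref{qrh}). It is used once, to find small split primes.

We do not prove LGO in full. The method says nothing about complete curves or subvarieties of higher dimension. It also fails for isogenies between factors which degenerate at different points, as on a curve in $Y(1)^2$ whose closure misses $(\infty,\infty)$.

\subsection{Implications for Zilber--Pink}

A polynomial height bound makes separate parameter height bounds unnecessary. Point counting therefore gives the following, for special subvarieties of all types.

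\begin{corollary}\label{zp}
An irreducible curve in $\Ag$ over $\Qbar$ which degenerates in every factor has only finitely many unlikely points.
\end{corollary}

The Zilber--Pink conjecture makes no assertion about just likely points. There are often infinitely many of them, and they are the main concern of Theorems~\ref{galois} and~\ref{height}.

\subsection{The strategy}

The G-functions method needs an algebraic relation between periods at each place where $s$ is close to the point of degeneration $s_0$. For Humbert surfaces the archimedean relation contains a factor $2\pi i$, which the construction of \cite{DO} cannot eliminate. We work with torsion points instead of periods.

\subsubsection{Equidistribution}
The height of $s$ is the sum of its proximities to $s_0$, so it defines a measure on the places of $\Qbar$. At each place of positive proximity, the toric part of the fibre at $s_0$ singles out a subgroup of $A_s[m]$. We show that these subgroups are equidistributed in their monodromy orbit once $h(s)$ exceeds a fixed power of $m$.

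\subsubsection{Places of good reduction}
At almost all finite places, this subgroup supports an inertia operator, which must lie in the Mumford--Tate group of $A_s$. When $s$ is exceptional, that is a rare event. Hence almost all of the height is carried by $O([\QQ(s):\QQ])$ places of the field of definition of $s$.

\subsubsection{The remaining places}
For many small primes $\ell$ we find a Galois orbit of subgroups of $A_s[\ell]$ which fills a proportion $O(1/\ell)$ of the monodromy orbit. This defines a set of places of small positive measure. Equidistribution at level $\ell\ell'$ makes these sets nearly independent in pairs. A measure space with few atoms cannot carry many such sets, so $h(s)$ cannot be large.

\subsection{Literature review}

Polynomial height bounds under multiplicative degeneration begin with Andr\'e \cite[Ch.~X]{And89}. The closest earlier results are those of Daw and Orr for $\Ag$ \cite{DO} and $Y(1)^n$ \cite{DO25}. Papas \cite{Pap22} and Urbanik \cite{Urb} allow more general degenerations, subject to conditions on the exceptional endomorphisms. Bhatta \cite{Bha} proves parameter height bounds for simple PEL types III and IV.

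Zilber--Pink has recently been proved without a boundary hypothesis for curves in $\mathcal{A}_2$ \cite{OAIa} and in $Y(1)^3$ \cite{Pap26}. The preprint \cite{OAIc}, which we know only through its citation in \cite{ADEF}, announces Zilber--Pink for mixed Shimura varieties. That would include Corollary~\ref{zp}, for which we therefore claim only an independent proof.

For just likely points, Habegger \cite{Hab10} bounds the height of isogenous pairs on asymmetric curves in $Y(1)^2$. Cadoret and Tamagawa \cite{CT} show that there are finitely many exceptional points of each degree. Their proof relies on Faltings's theorem and gives no height bound.

Several of our ideas are borrowed. Lifting exceptional points to level covers is the starting point of \cite{CT} and \cite{EHK}. Proposition~\ref{equi} is a form of Weil's decomposition theorem, as used by Bombieri \cite{Bom} in Runge's method, with polynomial dependence on the cover. Bilu and Parent \cite{BP} combined Runge's method with isogeny estimates on modular curves. The auxiliary abelian variety in Section~\ref{sec:mt} is modelled on a construction of Gaudron and R\'emond \cite{GR23}.

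\subsection{Structure of the paper}

Section~\ref{sec:prelim} fixes the setting and proves a comparison of heights. Section~\ref{sec:equi} proves equidistribution. Section~\ref{sec:mt} bounds $\Delta(s)$ in terms of height and degree, and Section~\ref{sec:orbits} constructs the small Galois orbits. The main results are proved in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We regard $\Qbar$ as a subfield of $\CC$. The letters $c$ and $\kappa$ denote large positive constants which depend only on the fixed data. Their values may change from one occurrence to the next.

For a place $w$ of $\Qbar$, let $|\cdot|_w$ extend the usual absolute value on $\QQ$. Let $dw$ be the measure which gives mass $[F_v:\QQ_v]/[F:\QQ]$ to the set of places above a place $v$ of a number field $F$. For points $p,q$ of projective space, put
\[
h(p)=\int\log\max_i|p_i|_w\,dw,\qquad
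\dist_w(p,q)=\frac{\max_{i,j}|p_iq_j-p_jq_i|_w}{\max_i|p_i|_w\,\max_j|q_j|_w}.
\]

\subsection{The setting}\label{setting}

To prove our results, we may pass to a finite cover of the curve and discard finitely many points. By Gabber's lemma, applied as in the proof of \cite[Lemma~6.6]{DO}, we may therefore work with the following data. From now on, $C$ denotes the complete curve.

\begin{enumerate}[(a)]
\item A smooth projective geometrically irreducible curve $C$ over a number field $K$, a regular projective model $\fC$ over $\cO_K$, and a semiabelian scheme $\fG\to\fC$. We write $\cG=\fG|_C$.
\item A dense open subset $C^*\subset C$ over which $\cG$ is a principally polarised abelian scheme $A$ of relative dimension $g$. We assume that $A[15]$ is constant and that the monodromy group has connected Zariski closure.
\item A point $s_0\in C(K)$ at which no non-zero abelian subvariety of the geometric generic fibre has potentially good reduction. The toric part $T$ of $\cG_{s_0}$ is identified with $\mathbb{G}_m^r$.
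\end{enumerate}

Fix $b\in C^*(\CC)$ near $s_0$. Let $\Lambda=H_1(A_b,\ZZ)$ and $V=\Lambda_\QQ$, with symplectic form $\psi$ and monodromy group $\Gamma$. The standard generators of $H_1(T(\CC),\ZZ)$ give vanishing cycles $\be=(e_1,\dots,e_r)$. They form a basis of a primitive isotropic sublattice $W\subset\Lambda$. The local monodromy at $s_0$ is $1+N$, where
\begin{equation}\label{eq:N}
N=\sum_{i,j}a_{ij}\,\psi(e_i,\cdot)\,e_j
\end{equation}
for a non-singular symmetric integer matrix $(a_{ij})$. Let $M\subset\GL(V)$ be the generic Mumford--Tate group, let $G=M^{\mathrm{der}}$, and let $\fg=\Lie G$.

Cover $C^*(\CC)$ by finitely many \textbf{charts}, each a small disc or a sector at a puncture, and join each chart to $b$ by a fixed path. For $s\in C^*(\Qbar)$, choose a chart containing $s$. This identifies $H_1(A_s,\ZZ)$ with $\Lambda$ and $A_s[m]$ with $\Lambda/m\Lambda$. The Mumford--Tate group $M_s$ of $A_s$ becomes a subgroup of $M$, and $s$ is exceptional if and only if $M_s\neq M$. Throughout, we write
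\[
F=K(s),\qquad d=[F:\QQ],\qquad \Gal_F=\Gal(\Qbar/F).
\]

\begin{lemma}\label{galois-in-mt}
For every prime $\ell$, the group $\Gal_F$ acts on $\Lambda\otimes\ZZ_\ell$ through $M_s(\QQ_\ell)$.
\end{lemma}

\begin{proof}
By a theorem of Serre, the component group of the Zariski closure of the image is independent of $\ell$ (see \cite{LP}). Since $A_s[15]$ is rational over $F$, it is both a $3$-group and a $5$-group, so it is trivial. The identity component lies in $M_s$ by \cite{Del}.
\end{proof}

\subsection{Two arithmetic inputs}

\begin{theorem}[{\cite{MW}, \cite[Th.~1.4]{GR14}}]\label{mw}
Let $B$ be a principally polarised abelian variety over a number field $F$, with stable Faltings height $h_{\mathrm{Fal}}(B)$. Then $|\disc\End(B)|$ is at most
\[
c\max\{[F:\QQ],h_{\mathrm{Fal}}(B)\}^\kappa,
\]
where $c$ and $\kappa$ depend only on $\dim B$. The same bound holds for the least degree of an isogeny from $B$ to any abelian variety which is $F$-isogenous to it.
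\end{theorem}

The next theorem was proved for Dirichlet $L$-functions in \cite{OAIb}. For general number fields, see \cite{Liu} and the account in \cite{FSW}.

\begin{theorem}[Quasi-Riemann hypothesis]\label{qrh}
There is an absolute constant $\theta\in[1/2,1)$ such that no Dedekind zeta function has a zero with real part greater than $\theta$.
\end{theorem}

By the explicit formula \cite{LO}, it follows that every number field $k$ satisfies
\begin{equation}\label{eq:pnt}
\sum_{\mathrm{N}\mathfrak p\leq x}\log \mathrm{N}\mathfrak p=x+O\bigl(x^\theta\log^2(x\,|\disc k|)\bigr)\qquad(x\geq2),
\end{equation}
with an implied constant depending only on $[k:\QQ]$.

\subsection{Comparison of heights on a curve}

We need N\'eron's quasi-equivalence of heights with polynomial dependence on the curve. A sharper statement for plane curves is in \cite{Hab17}.

\begin{lemma}\label{neron}
Let $a,a',D$ be positive integers. Let $X\subset\PP^a$ be an irreducible curve over $\Qbar$, of degree $\delta\leq D$, with infinitely many points of height at most $D$. Let $y_0,\dots,y_{a'}$ be forms of a common degree at most $a'$, with coefficients of height at most $D$. Let $p\in X(\Qbar)$ be a smooth point at which they do not all vanish. Write $y\colon\tilde X\to\PP^{a'}$ for the induced morphism on the normalisation, and put $\delta'=\deg y^*\cO(1)$. Then
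\[
h(y(p))\leq\Bigl(\frac{\delta'}{\delta}+\frac1D\Bigr)h(p)+cD^\kappa,
\]
where $c$ and $\kappa$ depend only on $a$ and $a'$.
\end{lemma}

\begin{proof}
Let $\mathfrak c$ be the conductor divisor on $\tilde X$. Then $2g(\tilde X)+\deg\mathfrak c\leq2p_a(X)\leq D^2$. Put $v=2D^3$ and $u=\lceil v\delta'/\delta\rceil+D^2$. The line bundle
\[
\cO_{\tilde X}(u)\otimes y^*\cO(-v)\otimes\cO(-\mathfrak c)
\]
has degree at least $2g(\tilde X)$, so it has a section which does not vanish at $p$. Multiply this section by the $v$-th powers of the coordinate sections of $y^*\cO(1)$. The products vanish on $\mathfrak c$, so they lie in $H^0(X,\cO(u))$. As $u\geq\delta$, they are restrictions of forms $f_0,\dots,f_{a'}$ of degree $u$ \cite{GLP}. These forms do not all vanish at $p$, and
\begin{equation}\label{eq:linear}
f_iy_j^v=f_jy_i^v\quad\text{on }X,\text{ for all }i,j.
\end{equation}

Regard \eqref{eq:linear} as a linear system in the coefficients of the $f_i$. It has at most $cD^\kappa$ unknowns. It suffices to impose it at the points of height at most $D$, so it is defined by equations of height at most $cD^\kappa$. By Cramer's rule, its solution space has a basis of vectors of height at most $cD^\kappa$. Some member $(f_i)$ of this basis does not vanish at $p$. For this member, $(f_i(p))_i$ and $(y_i(p)^v)_i$ are the same projective point. Hence $v\,h(y(p))\leq u\,h(p)+cD^\kappa$. Finally, $u/v\leq\delta'/\delta+1/D$.
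\end{proof}

\section{Equidistribution of toric torsion points}\label{sec:equi}

In this section $s$ is any point of $C^*(\Qbar)$, exceptional or not.

\subsection{The proximity measure}

Let $\fC_0\cong\Spec\cO_K$ be the closure of $s_0$ in $\fC$, and fix a local parameter $x\in K(C)$ at $s_0$. For finite $w$, put $\lambda_w(s)=-\log|t(s)|_w$, where $t$ is a local equation of $\fC_0$ at the reduction of $s$. For archimedean $w$, let $U_w$ be the component of $\{|x|_w<\epsilon\}$ containing $s_0$, where $\epsilon>0$ is small and fixed. Put $\lambda_w(s)=\log(\epsilon/|x(s)|_w)$ if $s\in U_w$, and $\lambda_w(s)=0$ otherwise.

Let $\nu_s$ be the measure $\lambda_w(s)\,dw$ on the set of places with $\lambda_w(s)>0$. It is invariant under $\Gal_F$. Its total mass is a Weil height for the divisor $s_0$, and we denote it by $h(s)$. Any other Weil height on $C$ is $O(1+h(s))$, and so is $h_{\mathrm{Fal}}(A_s)$.

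\subsection{Toric frames}

The fibre power $\fG^r$ is quasi-projective over $\cO_K$ \cite[XI, 1.13]{Ray}. Fix an immersion of it into a projective space over $\cO_K$.

For $m\geq2$, let $Q_m\in T^r\subset\cG^r_{s_0}$ be the tuple whose $i$-th member has $i$-th coordinate $\exp(2\pi\sqrt{-1}/m)$ and all other coordinates $1$. The scheme $\cG^r[m]$ is \'etale over $C$. Let $X_m$ be its connected component over $\Qbar$ through $Q_m$. The fibre of $X_m$ over $s$ is
\[
\Omega_m=\{\gamma\be\bmod m:\gamma\in\Gamma\}\subset(\Lambda/m\Lambda)^r.
\]
We call its elements \textbf{frames}, and we put $n_m=\#\Omega_m\leq m^{2gr}$.

\begin{lemma}\label{frames}
For each place $w$ with $\lambda_w(s)>0$ there is a homomorphism $\iota_w\colon T(\Qbar)_{\mathrm{tors}}\to A_s(\Qbar)$, such that:
\begin{enumerate}[(i)]
\item $\iota_{\tau w}\circ\tau=\tau\circ\iota_w$ for all $\tau\in\Gal_F$;
\item the tuple $\be_{w,m}=\iota_w(Q_m)$ lies in $\Omega_m$;
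\item every $\bp\in\Omega_m$ satisfies
\[
\int-\log\dist_w(\bp,Q_m)\,dw\leq\nu_s\{w:\be_{w,m}=\bp\}+c\log m.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The inclusion of $T$ extends to a homomorphism $\mathbb{G}_m^r\to\fG|_{\fC_0}$ \cite[I, 2.7]{FC}. As in \cite[Prop.~3.1]{DO}, it lifts uniquely to the formal completion of $\fC$ along $\fC_0$, by the rigidity of tori \cite[IX, 3.6]{SGA3}. If $w$ is finite and $\lambda_w(s)>0$, then $s$ is a $w$-adic point of this completion. Specialising at $s$ defines $\iota_w$.

If $w$ is archimedean, the periods of $T$ extend to holomorphic sections of $\ker(\exp)\subset\Lie\cG$ over $U_w$. Exponentiating their real span gives a real analytic family of homomorphisms $(S^1)^r\to\cG_t$ for $t\in U_w$. Its member at $t=s$ defines $\iota_w$.

Both constructions are canonical, which gives (i). In both cases, the image of $Q_m$ forms a section of $\cG^r[m]$ through $Q_m$ over a disc, which gives (ii).

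For (iii), first let $w$ be finite, and suppose that $\dist_w(\bp,Q_m)<|m|_w$. Then $\bp$ is a $w$-integral point of $\fG^r$, congruent to $Q_m$ modulo the ideal $\mathfrak a$ of radius $\dist_w(\bp,Q_m)$. Therefore $s\equiv s_0$ and $\be_{w,m}\equiv Q_m$ modulo $\mathfrak a$. So $\bp-\be_{w,m}$ is an $m$-torsion point $z$ of the formal group with $|z|_w<|m|_w$. Since $[m]z=mz+O(|z|_w^2)$, we get $z=0$. Thus $\bp=\be_{w,m}$ and $-\log\dist_w(\bp,Q_m)\leq\lambda_w(s)$.

Now let $w$ be archimedean, and suppose that $\eta=\dist_w(\bp,Q_m)$ is less than $1/(cm)$. The points $Q_m$ lie in a fixed compact torus. Hence $|x(s)|_w=O(\eta)$, and $\bp-\be_{w,m}=\exp(z)$ with $\|z\|=O(\eta)$. The vector $mz$ lies in the kernel of $\exp$ and in a neighbourhood of $0$ on which $\exp$ is injective, so $z=0$. Thus $\bp=\be_{w,m}$ and $-\log\eta\leq\lambda_w(s)+O(1)$.

At all other places the integrand is at most $-\log|m|_w$ or $\log(cm)$ respectively. These places contribute at most $c\log m$.
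\end{proof}

Since $\iota_w$ is a homomorphism, $\be_{w,mm'}$ reduces to $\be_{w,m}$ modulo $m$.

\subsection{Equidistribution}

\begin{proposition}\label{equi}
If $m\geq2$ and $h(s)\geq cm^\kappa$, then every $\bp\in\Omega_m$ satisfies
\[
\frac{h(s)}{3n_m}\leq\nu_s\{w:\be_{w,m}=\bp\}\leq\frac{2h(s)}{n_m}.
\]
\end{proposition}

\begin{proof}
Write $n=n_m$. Let $X$ be the projective closure of $X_m$, and let $\delta$ be its degree. By the comparison of Weil and canonical heights in a family \cite[Thm.~A]{Sil}, every torsion point of $A_t^r$, for $t\in C^*(\Qbar)$, has height at most $c(1+h(t))$. Hence $X$ has infinitely many points of height at most $c$. Letting $h(t)$ tend to infinity, we also get $\delta\leq cn$. The point $Q_m$ has bounded height, and $\bp$ is a smooth point of $X$.

We apply Lemma~\ref{neron} twice, with an integer $D$ such that $4n\delta\leq D\leq cn^2$, chosen large enough for its hypotheses to hold.

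First take the linear forms $z_iq_j-z_jq_i$, where $Q_m=(q_i)$. They vanish at $Q_m$, so $\delta'\leq\delta-1$. Their values at $\bp$ give a point of height $h(\bp)+h(Q_m)-I$, where $I$ is the integral in Lemma~\ref{frames}(iii). Therefore
\[
I\geq(1/\delta-1/D)\,h(\bp)-cD^\kappa.
\]

Next, embed $C$ by a fixed multiple $ks_0$. The projection $\cG^r\to C$ is given by fixed forms on each member of a finite open cover. For this map $\delta'=kn$, so
\[
h(s)\leq(n/\delta+1/D)\,h(\bp)+cD^\kappa.
\]

We have $(1-\delta/D)/(n+\delta/D)\geq1/n-1/(2n^2)$. Combining the two inequalities with Lemma~\ref{frames}(iii) and the hypothesis on $h(s)$ gives
\[
\nu_s\{w:\be_{w,m}=\bp\}\geq\Bigl(\frac1n-\frac1{2n^2}\Bigr)h(s)-cD^\kappa-c\log m\geq\Bigl(\frac1n-\frac2{3n^2}\Bigr)h(s).
\]
This implies the lower bound. For the upper bound, apply the last inequality to the other $n-1$ frames and subtract from the total mass $h(s)$.
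\end{proof}

\subsection{Inertia at the good places}

Fix a finite set $S$ of places of $K$, containing the archimedean ones, such that the following holds away from $S$. On a neighbourhood of $\fC_0$, the function $x$ is an equation of $\fC_0$, and $\fG$ is abelian wherever $x\neq0$. Call a place of $\Qbar$ \textbf{good} if it does not lie above $S$.

For a prime $\ell$ and a frame $\bp=\gamma\be\in\Omega_\ell$, put
\[
N(\bp)=\sum_{i,j}a_{ij}\,\psi(p_i,\cdot)\,p_j=\gamma N\gamma^{-1}\in\End(\Lambda/\ell\Lambda).
\]

\begin{lemma}\label{inertia}
Let $w\nmid\ell$ be a good place with $\lambda_w(s)>0$. Then $N(\be_{w,\ell})$ is the reduction of an element of $(\fm_s\otimes\QQ_\ell)\cap\End(\Lambda\otimes\ZZ_\ell)$.
\end{lemma}

\begin{proof}
Let $R$ be the completed strict henselisation of $\cO_K$ at $w$, with residue characteristic $p$. The Tate module $T_\ell A$ is lisse on $Y=\Spec R[[x]][1/x]$. By Abhyankar's lemma \cite[XIII, 5.3]{SGA1}, we have $\pi_1(Y)=\prod_{q\neq p}\ZZ_q(1)$, and this group is generated by the geometric local monodromy around $s_0$. So a generator acts on $T_\ell A$ as $1+N'$ with $N'^2=0$.

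The formal homomorphism in Lemma~\ref{frames} lifts $Q_\ell$ to a tuple of sections of $A[\ell]$ over $Y$. Up to a unit, $N'\bmod\ell$ is given by formula \eqref{eq:N} in terms of these sections. Indeed, this is an assertion over $\Qbar((x))$, so it may be checked over $\CC$.

The point $s$ gives a point of $Y$ over the completed maximal unramified extension of $F_w$, and our sections specialise to $\be_{w,\ell}$. Since $0<|x(s)|_w<1$, the inertia group at $w$ has non-zero image in $\ZZ_\ell(1)$. Hence some element of $\Gal_F$ acts as $1+uN'$ with $u\in\ZZ_\ell$ non-zero. By Lemma~\ref{galois-in-mt}, $N'\in\fm_s\otimes\QQ_\ell$.
\end{proof}

\section{The complexity of a Mumford--Tate group}\label{sec:mt}

Let $\pi_s$ be the orthogonal projection of $\End(V)$ onto $\fm_s$ for the trace form. It is a rational matrix with respect to a fixed basis of $\End(\Lambda)$. Let $H(s)$ be the maximum of $3$, its least common denominator, and the absolute values of the corresponding numerators.

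\begin{proposition}\label{complexity}
For every $s\in C^*(\Qbar)$, each of $|\disc\End(A_s)|$, $\Delta(s)$ and $H(s)$ is at most $c(d+h(s))^\kappa$.
\end{proposition}

\begin{proof}
The first bound is Theorem~\ref{mw}. Let $q$ be the denominator of $\pi_s$. We begin by showing that it suffices to bound $q$.

The lattice $\End(\Lambda)$ is unimodular, so the dual of $\fm_s\cap\End(\Lambda)$ is $\pi_s(\End(\Lambda))$. Hence $\Delta(s)\leq q^{4g^2}$. The space $\fm_{s,\RR}$ is stable under adjoints for the Hodge metric at $s$, so $\pi_s$ has norm $1$ for that metric. On a disc chart, the Hodge metric is comparable to a fixed metric. On a sector with local parameter $z$, they differ by at most a power of $|\log|z(s)||$ \cite[Thm.~6.6]{Sch}, and $|\log|z(s)||\leq cd(1+h(s))$. Hence $H(s)\leq cq(d+h(s))^\kappa$.

\emph{An auxiliary order.}
Let $\cE\subset\End(V)$ be the semisimple algebra spanned by $M_s(\QQ)$. For a prime $\ell$, the compact group $K_\ell=M_s(\QQ_\ell)\cap\GL(\Lambda\otimes\ZZ_\ell)$ is Zariski dense in $M_s$. Its $\ZZ_\ell$-span $R_\ell$ is therefore an order in $\cE\otimes\QQ_\ell$. Let $R\subset\cE\cap\End(\Lambda)$ be the order whose completion is $R_\ell$ for $\ell\mid q$, and which agrees with $\cE\cap\End(\Lambda)$ at the other primes.

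Let $M_s$ act by left multiplication, so that $\End(\Lambda)=H_1(A_s^{2g},\ZZ)$. Then $\cE$ is a Hodge substructure, and by Lemma~\ref{galois-in-mt} the completions of $R$ are stable under $\Gal_F$. So $R=H_1(B,\ZZ)$ for an abelian variety $B$ over $F$, and $B\times B'$ is $F$-isogenous to $A_s^{2g}$ for some $B'$. The endomorphisms of $B$ are the right multiplications by elements of $R$.

By Theorem~\ref{mw}, there is an isogeny $A_s^{2g}\to B\times B'$ of degree $e\leq c(d+h(s))^\kappa$. It identifies $e\End(A_s^{2g})$ with a sublattice of finite index in $\End(B\times B')$. So the discriminant of $\End(B\times B')$, for the trace form on homology, is also at most $c(d+h(s))^\kappa$. This lattice has $\End(B)$ as an orthogonal direct summand. Therefore the discriminant $\mathfrak d$ of $R$, for the regular trace, satisfies
\[
|\mathfrak d|\leq c(d+h(s))^\kappa.
\]

\emph{The denominator.}
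The groups $M_s$ fall into finitely many conjugacy classes in $\GL_{2g}(\Qbar)$. Indeed, a maximal torus of $M_s$ is generated by cocharacters with weights $0$ and $1$ on $V$. Once it is diagonalised, there are finitely many possibilities for the torus and for its roots. For each class, fix a split reductive group scheme over $\ZZ$ with a representation on $\ZZ^{2g}$ which realises it.

Let $\xi=\sum_ix_i\otimes x_i^*$, where $(x_i)$ and $(x_i^*)$ are dual bases of $\fm_s$. Then $\pi_s(z)=\sum_i\tr(x_i^*z)x_i$. Let $q_0$ be a common denominator of the corresponding tensors for our finitely many split models.

Fix $\ell\mid q$. A compact subgroup of the $\Qbar_\ell$-points of a split reductive group can be conjugated into its integral points over a finite extension of $\QQ_\ell$ \cite[Thm.~4.8]{BHKT}. So there are a finite extension $k/\QQ_\ell$ and a $K_\ell$-stable lattice $\Lambda'\subset V\otimes k$ such that $q_0\xi\in\End(\Lambda')^{\otimes2}$. Put $R'=(\cE\otimes k)\cap\End(\Lambda')$. Since $\fm_s\subset\cE$, we have $q_0\xi\in R'\otimes R'$.

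Now $R'$ is an order containing $R_\ell\otimes\cO_k$, so it lies in the dual lattice of $R_\ell\otimes\cO_k$. Thus
\[
\mathfrak dR'\subset R_\ell\otimes\cO_k\subset\End(\Lambda)\otimes\cO_k.
\]
It follows that $q_0\mathfrak d^2\pi_s$ is integral at $\ell$. Hence $q$ divides $q_0\mathfrak d^2$.
\end{proof}

\section{Small Galois orbits of toric subgroups}\label{sec:orbits}

\subsection{Monodromy}

Let $\mu$ be a Hodge cocharacter of $M_\CC$. The operator $N$ has type $(-1,-1)$ in the limit mixed Hodge structure at $s_0$ \cite{Sch}. By Deligne's splitting, $N$ therefore has weight $-1$ for some $M(\CC)$-conjugate of $\mu$. In particular, $\mu$ is non-trivial on each simple factor of $\fg_\CC$ in which $N$ has a non-zero component.

\begin{lemma}\label{monodromy}
The element $N\in\fg$ has a non-zero component in every simple factor of $\fg_\CC$, and $\Gamma$ is Zariski dense in $G$.
\end{lemma}

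\begin{proof}
The Zariski closure of $\Gamma$ is a normal subgroup of $G$ \cite[Thm.~1]{And92}, so the first assertion implies the second. Since $N$ is rational, it suffices to treat the $\QQ$-simple factors.

Suppose that $N$ has zero component in such a factor $\fg_2$. The subspace $\fg_2V$ is the homology of a non-zero abelian subscheme. By the assumption on $s_0$, $N$ acts non-trivially on it. So some $\QQ$-simple factor $\fg_1$, in which $N$ has a non-zero component, acts non-trivially on $\fg_2V$. Hence there is an irreducible constituent of $V_\CC$ on which a simple factor of $\fg_{1,\CC}$ and a simple factor of $\fg_{2,\CC}$ both act non-trivially. After a Galois conjugation, we may assume that $\mu$ is non-trivial on the second of these. It is non-trivial on the first because $N$ is. Then $\mu$ has at least three weights on $V_\CC$, which is absurd.
\end{proof}

The Jacobson--Morozov cocharacter of $N$ has weights in $\{1,0,-1\}$ on $V$, and its space of weight $1$ is $W_\QQ$. The associated parabolic subgroup $P\subset M$ is the stabiliser of $W_\QQ$. It is conjugate to its opposite, and it is proper in every simple factor by Lemma~\ref{monodromy}. We view $M/P$ inside the Grassmannian of $V$.

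For large $\ell$, the groups $G$, $M$ and $P$ have good reduction. Let $G(\FF_\ell)^+$ be the image of the $\FF_\ell$-points of the simply connected cover of $G$. It has bounded index in $G(\FF_\ell)$, and it is transitive on $(M/P)(\FF_\ell)$ by Lang's theorem. By strong approximation \cite[\S5]{Nori}, the image of $\Gamma$ modulo $\ell\ell'$ contains $G(\FF_\ell)^+\times G(\FF_{\ell'})^+$ for distinct large primes $\ell,\ell'$. In particular,
\begin{equation}\label{eq:indep}
n_{\ell\ell'}\geq n_\ell n_{\ell'}/c.
\end{equation}

\subsection{An orbit which is not dense}

\begin{lemma}\label{intransitive}
If $s$ is exceptional, then $\fg\not\subset\fm_s$, and the stabiliser of $\pi_s$ in $M$ has an orbit on $M/P$ of dimension less than $\dim M/P$.
\end{lemma}

\begin{proof}
The stabiliser is the normaliser of $M_s$. If $M_s$ were normal in $M$, it would contain all conjugates of its Hodge cocharacter, and so would equal $M$. Hence $M_s$ is not normal. In particular, $\fg\not\subset\fm_s$.

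Work over $\CC$, and write $M^{\mathrm{ad}}=\prod G_j$ and $M/P=\prod G_j/P_j$ with $G_j$ simple. Let $J\subsetneq M^{\mathrm{ad}}$ be the image of the identity component of the stabiliser, and let $J_j$ be its projection to $G_j$. We may assume that $\mu$ factors through $M_s$. It suffices to show that $J$ is not transitive on $M/P$. Suppose that it is.

By a theorem of Onishchik \cite{Oni} (see also \cite{Dem}), a proper connected subgroup $J_j\subset G_j$ is transitive on $G_j/P_j$ only in the following cases, up to isomorphism:
\begin{enumerate}
\item $\mathrm{PSp}_{2n}\subset\mathrm{PGL}_{2n}$, acting on $\PP^{2n-1}$, with $n\geq2$;
\item $\mathrm{G}_2\subset\mathrm{SO}_7$, acting on the quadric;
\item $\mathrm{SO}_{2n-1}\subset\mathrm{PSO}_{2n}$, acting on a family of maximal isotropic subspaces, with $n\geq4$.
\end{enumerate}
Case (1) is impossible because $P_j$ is conjugate to its opposite. The group $J_j$ contains the non-trivial cocharacter $\mu_j$, whose adjoint weights lie in $\{1,0,-1\}$. This rules out (2). In case (3), it forces $\mu_j$ to be conjugate to $(1,0,\dots,0)$. The elements of weight $-1$ in $\mathfrak{so}_{2n}$ then have rank at most $2$. So the component of $N$ has Jordan type $(3,1^{2n-3})$ or $(2^2,1^{2n-4})$, and $P_j$ is the stabiliser of an isotropic line or plane. This contradicts (3).

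Thus $J_j=G_j$ for all $j$. Since $J$ is proper, Goursat's lemma shows that its image in some $G_i\times G_j$ is the graph of an isomorphism. Then $G_i$ is transitive on a product $G_i/P'\times G_i/P''$, where $P'$ and $P''$ are proper parabolic subgroups containing a common Borel subgroup. This would give $\Lie P'+\Lie P''=\Lie G_i$. However, neither summand contains the lowest root space.
\end{proof}

\subsection{Reduction modulo small primes}

\begin{lemma}\label{specialise}
Let $Z$ be a fixed constructible subset of $\mathbb{A}^a_\ZZ\times\PP^{a'}_\ZZ$, and let $H\geq3$. Let $\pi\in\QQ^a$ have common denominator and numerators bounded by $H$, and suppose that $Z_\pi\neq\emptyset$. Then there are a positive integer $n\leq H^c$ and a number field $k$ of degree at most $c$, unramified outside $n$, with the following property. If $\ell\nmid n$ lies below a prime of $k$ of degree one, then $\pi$ is $\ell$-integral and the fibre of $Z$ over $\pi\bmod\ell$ has an $\FF_\ell$-point.
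\end{lemma}

\begin{proof}
By noetherian induction, the image of $Z_\QQ$ in $\mathbb{A}^a_\QQ$ is a finite union of locally closed subvarieties $U$, each having a finite \'etale cover $U'$ which maps into $Z$ over $U$. These data spread out over $\ZZ[1/n_0]$ for a fixed $n_0$. The point $\pi$ is a $\ZZ[1/n]$-point of some $U$, for a multiple $n\leq H^c$ of $n_0$. Any component of its preimage in $U'$ has the form $\Spec\cO_k[1/n]$.
\end{proof}

\begin{proposition}\label{primes}
Let $s$ be exceptional and let $L\geq c(\log H(s))^\kappa$. There are at least $\sqrt L$ primes $\ell\in[L,2L]$ at which $\pi_s$ is integral and the following hold.
\begin{enumerate}[(i)]
\item The proportion of $\bp\in\Omega_\ell$ with $\pi_sN(\bp)=N(\bp)$ is at most $c/\ell$.
\item There is a $\Gal_F$-orbit $\cW_\ell$ of subgroups of $A_s[\ell]$ such that the proportion $\rho_\ell$ of frames whose span lies in $\cW_\ell$ satisfies $0<\rho_\ell\leq c/\ell$.
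\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{monodromy}, finitely many fixed $\Gamma$-conjugates of $N$ span $\fg$. By Lemma~\ref{intransitive}, one of them is not fixed by $\pi_s$. This remains true modulo every prime not dividing a certain positive integer $n'\leq H(s)^c$. For such large $\ell$, the equation $\pi_s(\gamma N\gamma^{-1})=\gamma N\gamma^{-1}$ defines a proper subvariety of $G_{\FF_\ell}$ of bounded degree. It has at most $c\ell^{\dim G-1}$ rational points, while the image of $\Gamma$ has at least $\ell^{\dim G}/c$ elements. This proves (i).

Next, spread out $M$ and $P$ over an open subset of $\Spec\ZZ$. Let $Z$ be the set of pairs $(\pi,W')$, with $\pi$ an endomorphism of $\End(\Lambda)$ and $W'\in M/P$, such that the orbit of $W'$ under the stabiliser of $\pi$ in $M$ has dimension less than $\dim M/P$. These orbits form a single constructible family. Hence $Z$ is constructible, and the orbit attached to a point of $Z(\FF_\ell)$ has at most $c\ell^{\dim M/P-1}$ rational points.

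By Lemma~\ref{intransitive}, the fibre of $Z$ over $\pi_s$ is non-empty. Let $n$ and $k$ be given by Lemma~\ref{specialise}. Suppose that $\ell\nmid n$ is large and lies below a prime of $k$ of degree one. We obtain a point $(\pi_s\bmod\ell,W')\in Z(\FF_\ell)$, and we put $\cW_\ell=\Gal_F\cdot W'$. By Lemma~\ref{galois-in-mt}, $\Gal_F$ acts through the stabiliser of $\pi_s\bmod\ell$, so
\[
1\leq\#\cW_\ell\leq c\ell^{\dim M/P-1}.
\]
The span map $\Omega_\ell\to(M/P)(\FF_\ell)$ is an equivariant map of transitive $\Gamma$-sets, and its target has at least $\ell^{\dim M/P}$ elements. This proves (ii).

Finally, $\log|\disc k|\leq c\log H(s)$. By \eqref{eq:pnt}, at least $L/(c\log L)$ primes in $[L,2L]$ lie below a prime of $k$ of degree one. At most $c\log H(s)$ of them divide $nn'$.
\end{proof}

\section{Proof of height and Galois bounds}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{height}}

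Let $s\in C^*(\Qbar)$ be exceptional, and write $h=h(s)$. The field $F$ has at most $d\,\#S$ places above $S$. Choose
\[
L=c(d+\log H(s))^\kappa,
\]
with constants so large that Proposition~\ref{primes} applies, that $\sqrt L>d\,\#S$, and that $L/d$ exceeds the constants which appear below. Put $L'=L^{2gr+1}$.

Suppose that $h$ is so large that Proposition~\ref{equi} applies to every $m\leq4L'$. We shall reach a contradiction.

\emph{Step 1: the good places have small mass.}
Apply Proposition~\ref{primes} with $L'$ in place of $L$, and choose two of the resulting primes $\ell_1,\ell_2$. If $w\nmid\ell_i$ is good and $\lambda_w(s)>0$, then Lemma~\ref{inertia} shows that $\pi_s$ fixes $N(\be_{w,\ell_i})$. By Proposition~\ref{primes}(i) and Proposition~\ref{equi}, these places have mass at most $ch/L'$. Every good place is prime to $\ell_1$ or to $\ell_2$. Since $L$ is large, we obtain
\begin{equation}\label{eq:good}
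\nu_s\{\text{good places}\}\leq\frac{2ch}{L'}\leq\frac{h}{12(2L)^{2gr}}.
\end{equation}

\emph{Step 2: each prime selects a place of $F$.}
For each prime $\ell\in[L,2L]$ given by Proposition~\ref{primes}, put
\[
E_\ell=\{w:\lambda_w(s)>0,\ \iota_w(T[\ell])\in\cW_\ell\}.
\]
By Lemma~\ref{frames}(i), $E_\ell$ is stable under $\Gal_F$. It is therefore a union of sets $[v]$, where $[v]$ consists of all places above a place $v$ of $F$.

The group $\iota_w(T[\ell])$ is the span of $\be_{w,\ell}$, so Proposition~\ref{equi} gives $\nu_s(E_\ell)\geq\rho_\ell h/3$. Moreover, $\rho_\ell\geq1/n_\ell\geq(2L)^{-2gr}$. By \eqref{eq:good}, the part of $E_\ell$ above $S$ has mass at least $\rho_\ell h/4$. Hence there is a place $v_\ell$ of $F$ above $S$ with
\[
[v_\ell]\subset E_\ell,\qquad\nu_s([v_\ell])\geq\frac{\rho_\ell h}{4d\,\#S}.
\]

\emph{Step 3: two primes select the same place.}
There are more primes $\ell$ than places of $F$ above $S$. So $v_\ell=v_{\ell'}$ for some $\ell\neq\ell'$. If $w\in E_\ell\cap E_{\ell'}$, then $\be_{w,\ell\ell'}$ lies in a set of at most $\rho_\ell n_\ell\cdot\rho_{\ell'}n_{\ell'}$ frames. Proposition~\ref{equi} at level $\ell\ell'$, together with \eqref{eq:indep}, gives
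\[
\frac{\rho_\ell h}{4d\,\#S}\leq\nu_s(E_\ell\cap E_{\ell'})\leq c\rho_\ell\rho_{\ell'}h.
\]
Since $\rho_\ell>0$ and $\rho_{\ell'}\leq c/L$, we get $L\leq cd$. This contradicts the choice of $L$.

Therefore $h\leq cL^\kappa$. By Proposition~\ref{complexity},
\[
h\leq c\bigl(d+\log(d+h)\bigr)^\kappa,
\]
and this implies $h\leq cd^\kappa$. By the reductions in Section~\ref{setting}, Theorem~\ref{height} follows. \qed

\subsection{Proof of Theorem~\ref{galois}}

If $s$ is not exceptional, then $M_s=M$, and the two discriminants are independent of $s$. If $s$ is exceptional, then Theorem~\ref{height} and Proposition~\ref{complexity} give
\begin{equation}\label{eq:final}
\max\{|\disc\End(A_s)|,\ \Delta(s),\ H(s)\}\leq cd^\kappa.
\end{equation}
The degree $d$ is at most a constant times the degree of the image of $s$ in $\Ag$. \qed

\subsection{Proof of Corollary~\ref{zp}}

Let $\check X$ be the flag variety of $M$ in which the Hodge filtrations of the fibres lie. Its dimension is that of the special closure of the curve. For an endomorphism $\pi$ of $\End(V_\CC)$, let $Y_\pi\subset\check X$ be the closed subvariety on which $\pi$ preserves the induced filtration of $\End(V_\CC)$. Let $Y'_\pi$ be the set of points at which $Y_\pi$ has local dimension at most $\dim\check X-2$. The sets $Y'_\pi$ form a constructible family.

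On each chart, the period map $\varphi$ to $\check X$ is definable in $\RR_{\mathrm{an},\exp}$, by the nilpotent orbit theorem \cite{Sch}. The tensor $\pi_s$ has type $(0,0)$ at $s$, so $\varphi(s)\in Y_{\pi_s}$. A tangent vector to $Y_{\pi_s}$ at this point is an element $z\in\fg^{-1,1}$ such that $z\cdot\pi_s$ preserves the Hodge filtration. As $z\cdot\pi_s$ has type $(-1,1)$, it must vanish. So $z$ normalises $\fm_{s,\CC}$, and taking its bracket with the derivative of the Hodge cocharacter gives $z\in\fm_s^{-1,1}$. This space has dimension $\dim\langle s\rangle$. Thus $\varphi(s)\in Y'_{\pi_s}$ whenever $s$ is unlikely.

Suppose that there are unlikely points $s$ of arbitrarily large degree $d$. Galois conjugates of special subvarieties are special, so the conjugates of $s$ over $K$ are unlikely too. One chart contains at least $d/c$ of them. By \eqref{eq:final}, they give points of the definable set
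\[
\{(\pi,t):\pi\text{ real},\ t\text{ in the chart},\ \varphi(t)\in Y'_\pi\}
\]
with distinct coordinates $t$, and with $\pi$ rational of multiplicative height at most $cd^\kappa$. For large $d$, the counting theorem of Habegger and Pila \cite[Cor.~7.2]{HP} yields a continuous path in this set along which $\pi$ is semialgebraic and $t$ is not constant.

Along this path, $\pi$ stays in a complex algebraic set of dimension at most one. The union of the corresponding sets $Y'_\pi$ lies in a proper subvariety of $\check X$. This subvariety contains $\varphi(t)$ along a non-constant path. By analytic continuation, it contains the whole image of the period map on the universal cover, and hence a $\Gamma$-orbit. This contradicts Lemma~\ref{monodromy}.

So the unlikely points have bounded degree. By Theorem~\ref{height} they have bounded height, and Northcott's theorem completes the proof. \qed

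\end{document}
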